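\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\L}{\mathcal L}
\renewcommand{\H}{\mathcal H}
\renewcommand{\d}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\e}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}

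\title{Hypoelliptic waves beyond analyticity:\\ the exact regularity threshold for unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Let $\L$ be a sum of squares satisfying H\"ormander's condition on a compact manifold. When the coefficients are real-analytic, Laurent and L\'eautaud proved a stability estimate, in the optimal time, for solutions of $(\d_t^2+\L)u=0$ observed from an open set. We determine how much regularity such an estimate requires, among the regular Denjoy--Carleman classes $C^M$.

If $\sum_p\sqrt{M_{p-1}/(pM_p)}=\infty$, the estimate holds in the same time, with an explicit cost that reduces to theirs in the analytic class. This condition is strictly weaker than quasi-analyticity, and allows compactly supported coefficients.

If the series converges, there is a contact sub-Laplacian of class $C^M$ in dimension three with an eigenfunction that vanishes on an open set. Unique continuation therefore fails for smooth coefficients and in every Gevrey class of order greater than one.

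In step two, the cost is optimal in all the non-quasi-analytic classes covered by the first result.

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Consider a compact connected manifold $\M$ of dimension $d\ge2$, without boundary, carrying a positive density and real vector fields $X_1,\dots,X_m$. Taking adjoints with respect to the density, we set
\[
\L=\sum_{i=1}^mX_i^*X_i .
\]

\begin{assumption}\label{a:H}
The $X_i$ and their iterated Lie brackets span the tangent space at each point.
\end{assumption}

Then $\L$ is nonnegative and selfadjoint, with discrete spectrum and smooth eigenfunctions. We put $\|u\|_{\H^s_\L}=\|(1+\L)^{s/2}u\|_{L^2}$ and $|\xi|_\L^2=\sum_i\langle\xi,X_i\rangle^2$. The sub-Riemannian distance $d_\L(x,x')$ is the infimum of the times needed to go from $x$ to $x'$ along a curve with $\dot\gamma=\sum a_iX_i(\gamma)$ and $\sum a_i^2\le1$. It is finite by the Chow--Rashevski theorem. By Rothschild and Stein \cite[Theorem 17]{RS}, if the brackets of length at most $k$ span the tangent space on the support of $\chi\in C^\infty(\M)$, then
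\begin{equation}\label{e:sub}
\|\chi u\|_{H^{1/k}}\le C\|u\|_{\H^1_\L}.
\end{equation}

We study the wave equation
\begin{equation}\label{e:wave}
(\d_t^2+\L)u=0,\qquad (u,\d_tu)|_{t=0}=(u_0,u_1)\in\H^1_\L\times L^2 .
\end{equation}
The main theorem of Laurent and L\'eautaud \cite{LL} is the following. Suppose that all the data are real-analytic and that brackets of length at most $k$ suffice everywhere. Let $\omega$ be a nonempty open set and $T>\sup_xd_\L(x,\omega)$. Then, for large $\mu$,
\begin{equation}\label{e:LL}
\|(u_0,u_1)\|_{L^2\times\H^{-1}_\L}\le Ce^{\kappa\mu^k}\|u\|_{L^2((-T,T)\times\omega)}+\frac1\mu\|(u_0,u_1)\|_{\H^1_\L\times L^2}.
\end{equation}
The time is sharp because of finite speed of propagation \cite{Mel,BZ}, and the exponent $k$ is sharp for Grushin operators \cite{LL}. This leaves the analyticity hypothesis, which is the subject of this paper.

To measure regularity, we fix a continuous function $N:[1,\infty)\to[1,\infty)$ such that
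\begin{equation}\label{e:N}
N(1)=1,\qquad N(r)/r\text{ is nondecreasing},\qquad N(2r)\le KN(r)\text{ for some constant }K\ge2 .
\end{equation}
We set $M_0=1$ and $M_p=N(1)\cdots N(p)$. Conditions \eqref{e:N} are the usual ones: $M_p/p!$ is log-convex and $(M_p)$ has moderate growth. A function is \emph{of class $C^M$} if it satisfies, locally, $|\d^\alpha a|\le C^{|\alpha|+1}M_{|\alpha|}$ for all $\alpha$. This class contains the analytic functions. It is stable under products, differentiation, composition, inversion of diffeomorphisms, and solution of differential equations with parameters \cite{Kom,RaS}. By the Denjoy--Carleman theorem it is quasi-analytic, that is, contains no nonzero compactly supported function, exactly when $\int_1^\infty dr/N(r)=\infty$.

\begin{assumption}\label{a:M}
The manifold, the density and the fields $X_i$ are of class $C^M$.
\end{assumption}

\subsection{Main results}

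All the results are governed by the function
\[
\Theta(n)=\int_1^n\frac{dr}{\sqrt{rN(r)}} .
\]
The condition $\Theta(\infty)=\infty$ is equivalent to the divergence of the series in the abstract. When it holds, we define for $\kappa>0$ and $\xi\ge1$
\[
F_\kappa(\xi)=\Theta^{-1}\big(\Theta(N^{-1}(\xi))+\kappa\big).
\]

\subsubsection{Quantitative approximate observability of the wave equation}

\begin{theorem}\label{t:main}
Suppose that $\Theta(\infty)=\infty$ and that Assumptions \ref{a:H} and \ref{a:M} hold. Let $\omega\subset\M$ be open and nonempty, and let $T>\sup_xd_\L(x,\omega)$. Let $k\ge2$ be such that the brackets of length at most $k$ span the tangent space at each point of $\M\setminus\omega$. Then there are $\kappa,\mu_0>0$ such that, for all $\mu\ge\mu_0$ and all solutions of \eqref{e:wave},
\begin{equation}\label{e:main}
\|(u_0,u_1)\|_{L^2\times\H^{-1}_\L}\le e^{F_\kappa(\mu^k)}\|u\|_{L^2((-T,T)\times\omega)}+\frac1\mu\|(u_0,u_1)\|_{\H^1_\L\times L^2}.
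\end{equation}
\end{theorem}

For elliptic operators ($k=1$), estimate \eqref{e:LL} is already known for smooth coefficients \cite{LL15}.

\begin{example}[Analytic coefficients]
If $N(r)=r$, then $F_\kappa(\xi)=e^\kappa\xi$. We recover \eqref{e:LL}, with $k$ now measured only outside $\omega$.
\end{example}

\begin{example}[Logarithmic classes]
Let $N(r)=r(1+\log r)^\beta$, so that $M_p$ is $p!\,(\log p)^{\beta p}$ up to geometric factors. The class is quasi-analytic if and only if $\beta\le1$, whereas $\Theta(\infty)=\infty$ if and only if $\beta\le2$. In the latter range $F_\kappa(\xi)\le\xi\exp(C(\log\xi)^{\beta/2})$ for large $\xi$. For $1<\beta<2$, the theorem thus gives the cost $\exp(\mu^{k+o(1)})$ in a class that has partitions of unity.
\end{example}

\subsubsection{Optimality}

On $\R^3$, with coordinates $(s,y,z)$, take $X_1=\d_s$ and $X_2=\d_y+s\d_z$. Let $\M_H$ be the quotient by the translations of $2\pi$ in $y$ and in $z$ and by the map $(s,y,z)\mapsto(s+1,y,z+y)$. This is a compact Heisenberg manifold. It inherits $X_1$, $X_2$ and the Lebesgue measure, and it contains $(-\frac12,\frac12)\times(\R/2\pi\Z)^2$. Given a field $B$ of real symmetric $2\times2$ matrices with $|B|<1$, we put
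\[
\L_B=-\sum_{i,j}X_i(I+B)_{ij}X_j=\sum_i\widetilde X_i^*\widetilde X_i,\qquad \widetilde X_i=\sum_j\big((I+B)^{1/2}\big)_{ij}X_j .
\]
This is the sub-Laplacian of a metric on the standard contact distribution. It satisfies Assumption \ref{a:H} with $k=2$, and Assumption \ref{a:M} if $B\in C^M$.

\begin{theorem}\label{t:counter}
Suppose that $\Theta(\infty)<\infty$, and let $0<\e<\frac14$. There is $B\in C^M$, with $|B|\le\e$, such that $\L_B$ has an eigenfunction supported in $\{|s|\le\e\}$.
\end{theorem}

This applies to the Gevrey classes $N(r)=r^\sigma$ for all $\sigma>1$. In particular \eqref{e:LL} is false for $C^\infty$ coefficients, whatever the time and whatever the cost. The next result concerns the cost in Theorem \ref{t:main}.

\begin{theorem}\label{t:cost}
Suppose that $\Theta(\infty)=\infty$ and that $C^M$ is not quasi-analytic. Let $\omega=\{\frac14<|s|<\frac12\}\subset\M_H$, and let $\kappa(\mu)$ be any positive function tending to $0$ at infinity. There is $B\in C^M$ such that, for $\L=\L_B$ and for all $T,C,\mu_0>0$, estimate \eqref{e:main} fails when $e^{F_\kappa(\mu^k)}$ is replaced by $Ce^{F_{\kappa(\mu)}(\mu^2)}$.
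\end{theorem}

\subsubsection{Eigenfunction tunneling}

\begin{corollary}\label{c:eig}
The following statements are equivalent:
\begin{enumerate}
\item $\Theta(\infty)=\infty$;
\item under Assumptions \ref{a:H} and \ref{a:M}, a solution of \eqref{e:wave} that vanishes on $(-T,T)\times\omega$, with $\omega\neq\emptyset$ open and $T>\sup_xd_\L(x,\omega)$, is zero;
\item under Assumptions \ref{a:H} and \ref{a:M}, no eigenfunction vanishes on a nonempty open set.
\end{enumerate}
When they hold, and with $\omega$ and $k$ as in Theorem \ref{t:main}, there are $C,\kappa>0$ such that $\L\varphi=\lambda\varphi$ implies
\[
\|\varphi\|_{L^2(\M)}\le C\exp\big(F_\kappa((1+\lambda)^{k/2})\big)\|\varphi\|_{L^2(\omega)} .
\]
\end{corollary}

\subsection{Comparison to other works}

\subsubsection{Uniqueness results}

For analytic sums of squares, unique continuation is due to Bony \cite{Bo}, who derived it from Holmgren's theorem. Estimate \eqref{e:LL} rests on the quantitative Holmgren theorem of \cite{LL15}. It was applied to damped equations in \cite{LL21}, again for analytic coefficients.

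F\"urd\"os \cite{Fu} and F\"urd\"os, Nenning, Rainer and Schindl \cite{FNRS} extended Holmgren's theorem and Bony's results to quasi-analytic coefficients. In the quasi-analytic range, therefore, what is new in Theorem \ref{t:main} is the estimate. Outside that range we know of no earlier uniqueness theorem for general sums of squares, even a qualitative one. The known results of lower regularity need special structure: dimension two \cite{W}, or operators of Baouendi--Grushin type, as in \cite{Ga} and the partially analytic examples of \cite{LL}.

\subsubsection{Counterexamples}

For a large class of sums of squares $\L$, Bahouri \cite{Ba} constructed smooth potentials $V$ such that $\L+V$ fails local unique continuation. In Theorem \ref{t:counter} there is no potential, the operator is real and selfadjoint, and the solution is a global eigenfunction. We know of no earlier example of this kind under H\"ormander's condition. The idea of passing through a sequence of Fourier modes of increasing frequency is classical. It was used by Pli\'s \cite{Pl} and Miller \cite{Mi} for elliptic operators with H\"older coefficients.

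\subsection{Sketch of the proofs and plan of the paper}

Here is a heuristic explanation of the threshold. At precision $e^{-n}$, a coefficient of class $C^M$ has no frequency above $N(n)$. At frequencies up to $N(n)$, the curvature of a Carleman weight for a sum of squares need only be of order $N(n)$. If a solution has size $e^{-n(s)}$ at distance $s$ from a hypersurface, one thus expects $n''\lesssim N(n)$. By the Keller--Osserman criterion, such an $n$ can blow up at a finite distance exactly when $\Theta(\infty)<\infty$.

The proof of Theorem \ref{t:main} accordingly advances by steps of length comparable to $\sqrt{n/N(n)}$, each of which divides $n$ by a constant. It does not use Holmgren's theorem. We damp the tangential frequencies by a Gaussian multiplier, an idea that goes back to Tataru \cite{Ta} and was adapted to Gevrey coefficients in \cite{FLL}. We handle the time variable with the Kannai transform \cite{Ka}, which turns waves into solutions of the heat equation; compare the use of a Gaussian transform in \cite{Ro}. A parabolic Carleman estimate with an explicit weight then gives the sharp speed.

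These tools are set up in Section \ref{s:tools}. Section \ref{s:wave} contains the iteration, and passes from the local to the global statement by a touching argument in the spirit of \cite{Bo} and of the theory of viscosity solutions. Section \ref{s:opt} contains the constructions.

\begin{remark}
The threshold is exact for every $N$ satisfying \eqref{e:N}. The optimality of the \emph{cost} is known in the analytic class by \cite{LL}, and for $k=2$ in the non-quasi-analytic classes by Theorem \ref{t:cost}. We do not prove it in the remaining cases.
\end{remark}

\section{A Carleman estimate at low frequency}\label{s:tools}

\subsection{Definitions and tools}

From now on $n$ is a large integer and $\delta=\delta(n)=n/N(n)\le1$. The constants $C,c>0$ do not depend on $n$ or on the solution. An unlabelled norm is an $L^2$ norm or an operator norm on $L^2$. By \eqref{e:N}, for $a\ge1$,
\begin{equation}\label{e:elem}
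aN(r)\le N(ar)\le Ka^{\log_2K}N(r),\qquad \sqrt{\delta(ar)}\,\log a\le\Theta(ar)-\Theta(r)\le\sqrt{\delta(r)}\,\log a .
\end{equation}
In particular $N(n)$ grows at most polynomially. Hence $M_{p+q}\le C_q2^pM_p$. Also $M_p/p!\le(K/\delta)^{p-1}$ for $1\le p\le2n$. So a function $a$ of class $C^M$ satisfies, on compact sets,
\begin{equation}\label{e:coef}
|\d^{\alpha+\beta}a|\le C_\beta\,C^{|\alpha|}\,\alpha!\;\delta^{-(|\alpha|-1)_+}\qquad(|\alpha|\le2n),
\end{equation}
with $C$ independent of $\beta$.

We shall use Ehrenpreis cutoffs \cite[Sections 1.4 and 8.4]{H1}. Given a compact subset $\K$ of an open set $U$, there are $\chi_n\in C_c^\infty(U)$, equal to $1$ near $\K$ and supported in a fixed compact set, such that
\[
|\d^{\alpha+\beta}\chi_n|\le C_\beta(Cn)^{|\alpha|}\qquad(|\alpha|\le n).
\]
We call them \emph{$n$-cutoffs}. Taking products gives partitions of unity with the same bounds.

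For a function $w$ of time, we write $w_\theta=h_\theta*w$, where $h_\theta(t)=(4\pi\theta)^{-1/2}e^{-t^2/4\theta}$. Thus $\d_\theta w_\theta=\d_t^2w_\theta$. If $u$ solves \eqref{e:wave}, then $u_\theta(t)=e^{-\theta\L}u(t)$. We also set
\[
\Gamma_{T'}(t,\theta)=\exp\Big(-\frac{(T'-|t|)^2}{4\theta}\Big)\qquad(|t|\le T'\le T).
\]

\begin{lemma}\label{l:heat}
Let $w$ be a continuous Banach-valued function with $\|w(t)\|\le C_1(1+|t|)$, and let $\theta\le1$. Assume that one of the following quantities is at most $\eta$ for all $|t|\le T'$:
\begin{enumerate}
\item $\|w_{\theta'}(t)\|$, for some fixed $\theta'\le\theta$;
\item twice the mean of $\|w_{\theta'}(t)\|$ over $\theta'$ in a fixed subinterval of $(0,\theta/2]$.
\end{enumerate}
Then $\|w_\theta(t)\|\le\eta+C_0\Gamma_{T'}(t,\theta)$ for $|t|\le T'$, where $C_0$ depends only on $C_1$ and $T$.
\end{lemma}

\begin{proof}
Write $w_\theta=h_{\theta-\theta'}*w_{\theta'}$ and split the integral at $|t'|=T'$. The outer part is at most $C_0\Gamma_{T'}$. In the second case, use $h_{\theta-\theta'}\le\sqrt2\,h_\theta$ and average in $\theta'$.
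\end{proof}

Next, let $\Sigma$ be a $C^M$ hypersurface whose conormal $\xi$ at a point $x_0$ satisfies $|\xi|_\L\ne0$. Following the Hamiltonian flow of $\frac12|\xi|_\L^2$ from the unit conormals gives \emph{normal coordinates} $(s,y)\in\R\times\R^{d-1}$, centred at $x_0$. In them $\Sigma=\{s=0\}$ and $|\xi|_\L^2=\xi_s^2+q(s,y,\xi_y)$; see \cite[Corollary C.5.3]{H3}. They are of class $C^M$, by the stability properties recalled above.

Write $X_i=b_i\d_s+Y_i$ with $Y_i$ tangential. Then $\sum b_i^2=1$ and $\sum b_iY_i=0$, so that $\sum|X_iu|^2=|\d_su|^2+\sum|Y_iu|^2$. After multiplying $u$ by the square root of the density, which we always do in these coordinates, we get
\begin{equation}\label{e:normal}
\L=-\d_s^2+\sum_jZ_j^2+V,\qquad \|\d_su\|+\sum_j\|Z_ju\|\le C\|u\|_{\H^1_\L}.
\end{equation}
Here $Z_j=-\mathrm i\,(Y_j+\frac12\operatorname{div}Y_j)$, and $V$ is of class $C^M$. We fix $L,r>0$ such that the coordinates are defined near $[-2L,2L]\times\overline B_{3r}$.

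\subsection{Conjugation by a Gaussian}

With a constant $R_0\ge1$ chosen in the next lemma, set
\[
W=W_n=R_0N(n),\qquad b=n/W^2,\qquad G=G_n=e^{b\Delta_y}.
\]
Note that $b$ decreases as $n$ increases.

\begin{lemma}\label{l:conj}
For $R_0$ large enough and all large $n$, there are bounded operators $\widetilde V$ and $\widetilde Z_j=\sA_j+\mathrm i\sB_j$ on $L^2(\R^{d-1})$, smooth in $s\in[-2L,2L]$, with the following properties. For $g$ supported in $\overline B_r$,
\begin{equation}\label{e:conj}
\|GZ_jg-\widetilde Z_jGg\|+\|GVg-\widetilde VGg\|\le e^{-2n}\|g\| .
\end{equation}
The operators $\sA_j,\sB_j$ are selfadjoint, $\|\widetilde V\|\le C$, and
\begin{equation}\label{e:comm}
\begin{aligned}
\|\sA_j\|+\|\d_s\sA_j\|+\|[\sA_j,\sA_l]\|&\le CW,\\
\|\sB_j\|+\|\d_s\sB_j\|+\|[\sA_j,\sB_l]\|&\le Cn,\qquad \|[\sB_j,\sB_l]\|\le Cn^2/W .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
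Each $Z_j$, and $V$, is a sum of terms $D_y^\beta\circ a$ with $|\beta|\le1$ and $a\in C^M$. The coefficient $a$ is real if $|\beta|=1$. Let $h_b$ denote the heat kernel on $\R^{d-1}$. We have
\[
GD^\beta(ag)(y)=\int D^\beta h_b(y-y')\,a(y')g(y')\,dy' .
\]
Fix $\chi_0\in C_c^\infty(B_{3r})$ equal to $1$ on $B_{2r}$, and $\chi_1\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. We make three approximations, whose errors we measure in operator norm.

First, multiply by $\chi_0(y)$. By Schur's test the error is at most $CWe^{-r^2/8b}\le CWe^{-r^2R_0^2n/8}$.

Second, replace $a(y')$ by its Taylor polynomial of degree $n-1$ at $y$. By \eqref{e:coef}, the remainder is at most $C(C|y-y'|/\delta)^n$. Moreover $\int|D^\beta h_b|\,|y|^n\le CW(C\sqrt{nb})^n$, and $\sqrt{nb}=\delta/R_0$. So the error is at most $CW(C/R_0)^n$. We are left with the pseudodifferential operator with symbol
\[
\chi_0(y)\sum_{|\alpha|<n}\frac{\d_y^\alpha a(y)}{\alpha!}\,D_\xi^\alpha\big(\xi^\beta e^{-b\xi^2}\big).
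\]

Third, multiply this symbol by $\chi_1(\xi/W)$. For $|\xi|\ge3W$, Cauchy's inequality on a polydisc of radius $W/\sqrt d$ bounds the $\xi$-derivative above by $CW(\sqrt d\,n/W)^{|\alpha|}e^{-3n}$. So the error is at most $CWe^{-3n}\sum_\alpha(C/R_0)^{|\alpha|}$.

For $R_0$ large, all three errors are $O(We^{-3n})$. What remains is $\sigma(s,y,D)Gg$, where
\[
\sigma=\chi_0(y)\chi_1(\xi/W)\sum_{|\alpha|<n}\frac{\d_y^\alpha a}{\alpha!}\,p_\alpha(\xi),\qquad p_\alpha=e^{b\xi^2}D_\xi^\alpha\big(\xi^\beta e^{-b\xi^2}\big).
\]
This defines $\widetilde Z_j$ and $\widetilde V$, and gives \eqref{e:conj}.

For $\alpha\neq0$ and complex $|\xi|\le5W$, Cauchy's inequality with radius $|\alpha|W/n$ gives $|p_\alpha|\le CW^{|\beta|}(Cn/W)^{|\alpha|}$. By \eqref{e:coef}, the terms with $\alpha\ne0$ therefore add up to $O(nW^{|\beta|-1})$. The same holds for each derivative in $(s,y,\xi/W)$.

Use semiclassical quantization with parameter $1/W$. We have shown that $\widetilde Z_j=W\operatorname{Op}(a_j)+n\operatorname{Op}(r_j)$, where $a_j$ is real and all derivatives of $a_j,r_j$ are bounded uniformly in $n$. Likewise $\widetilde V$ has a symbol with uniformly bounded derivatives. For such symbols the operators are uniformly bounded, commutators are $O(1/W)$, and $\operatorname{Op}(a)^*-\operatorname{Op}(\bar a)$ is $1/W$ times an operator of the same kind \cite[Chapter 4]{Zw}. As $n\le W$, the selfadjoint and skew-adjoint parts of $\widetilde Z_j$ satisfy \eqref{e:comm}.
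\end{proof}

\subsection{The weight and the estimate}

The fact that $A$ can be taken arbitrarily close to $1$ in the next lemma is what gives the sharp time.

\begin{lemma}\label{l:weight}
Let $1<A<\sqrt2$. There are $\vartheta_1>1$, a compact interval $I\subset(1,\vartheta_1)$ of positive length, a cutoff $\zeta(\vartheta,\sigma)\in C_c^\infty((1,\vartheta_1)\times(-1,2))$, and a smooth real function $\varphi$ defined near $\supp\zeta$, such that:
\begin{enumerate}
\item $\varphi_{\sigma\sigma}>0$ and $\mathcal B:=4\varphi_\sigma^2\varphi_{\sigma\sigma}+4\varphi_\sigma\varphi_{\sigma\vartheta}+\varphi_{\vartheta\vartheta}>0$ on $\supp\zeta$;
\item $\varphi\le A^2/4\vartheta$ on $\supp\zeta$;
\item $\supp d\zeta\subset\{\sigma\le0\}\cup\{\varphi\le0\}$;
\item $\zeta=1$ and $\varphi>0$ on $I\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=(\sqrt A-1)/3$. For $1<\nu<2$ and $0<x_*<\eta$, consider the convex function $g(x)=\frac A4(x^\nu-x_*^\nu)$ on $[x_*/2,\sqrt A]$. Setting $q=\frac A4\nu^2x^{\nu-2}$, we compute
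\[
4g'^2g''-4g'^2+2g=\frac A2x^\nu\Big(f(q)-(x_*/x)^\nu\Big),\qquad f(q)=2\,\frac{\nu-1}{\nu}\,q^2-2q+1 .
\]
For $\nu=2$ we would have $q=A$ and $f(q)=(q-1)^2$. So we can fix $\nu<2$ such that $q\ge(1+A)/2$ for $0<x\le\sqrt A$, and $f\ge c>0$ on $[(1+A)/2,\infty)$. Since $q\to\infty$ as $x\to0$, there is $x_1>0$ such that $f(q)>4$ for $x\le x_1$. We always have $(x_*/x)^\nu\le4$. Choose $x_*$ so small that $(x_*/x_1)^\nu<c$. Then
\begin{equation}\label{e:g}
4g'^2g''-4g'^2+2g>0\quad\text{on }[x_*/2,\sqrt A].
\end{equation}

Take a smooth function $\beta\le1+2\eta$ on $[0,1]$, equal to $1+2\eta$ near $\frac12$ and to $-\eta$ near $0$ and $1$. Put
\[
x=\beta\Big(\frac{\log\vartheta}{\log\vartheta_1}\Big)-\sigma,\qquad \varphi=\frac{g(x)}{\vartheta},\qquad \zeta=\zeta_1(\sigma)\zeta_2(x).
\]
Here $\zeta_1$ rises from $0$ to $1$ inside $(-\eta,0)$, and $\zeta_2$ rises from $0$ to $1$ inside $(x_*/2,x_*)$. On $\supp\zeta$ we have $x_*/2\le x\le\sqrt A$, and $\vartheta^3\mathcal B$ equals the left side of \eqref{e:g} up to $O(1/\log\vartheta_1)$. So the first property holds for $\vartheta_1$ large. The other three follow from the construction, with $I$ a small interval around $\sqrt{\vartheta_1}$.
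\end{proof}

For $0<\e<1$ we introduce the scales
\[
\ell=\ell_n=\e\sqrt{n/W}\le\e,\qquad \Lambda=\Lambda_n=n/\ell^2=W/\e^2,\qquad \tau=n/\ell .
\]
Given $|S|\le L$, we use the variables $\vartheta=\Lambda\theta$ and $\sigma=(s-S)/\ell$, and we set
\[
\phi(\theta,s)=n\varphi(\vartheta,\sigma),\qquad P=\d_\theta-\d_s^2+\sum_j\widetilde Z_j^2+\widetilde V .
\]

\begin{proposition}\label{p:carl}
Fix $A$, and then $\e\le L/4$ sufficiently small. For large $n$, every smooth $L^2(\R^{d-1})$-valued function $z(\theta,s)$ supported in $\supp\zeta$ satisfies
\[
\|e^\phi z\|+\|e^\phi\d_sz\|\le C\|e^\phi Pz\| .
\]
\end{proposition}

\begin{proof}
In this proof the constants do not depend on $\e$. Let $w=e^\phi z$ and $E=\tau^2\|w\|^2+\|\d_sw\|^2$. Put
\[
Q_1=\sum_j(\sA_j^2-\sB_j^2),\qquad Q_2=\sum_j(\sA_j\sB_j+\sB_j\sA_j).
\]
Then $e^\phi(P-\widetilde V)e^{-\phi}=P_++P_-$, where
\[
P_+=-\d_s^2-\phi_s^2-\phi_\theta+Q_1,\qquad P_-=\d_\theta+2\phi_s\d_s+\phi_{ss}+\mathrm iQ_2
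\]
are symmetric and skew-symmetric respectively. Hence $\|(P_++P_-)w\|^2\ge\|P_+w\|^2+([P_+,P_-]w,w)$.

The part of $([P_+,P_-]w,w)$ that involves neither $Q_1$ nor $Q_2$ is
\[
\int4\phi_{ss}|\d_sw|^2+\big(4\phi_s^2\phi_{ss}+4\phi_s\phi_{s\theta}+\phi_{\theta\theta}-\phi_{ssss}\big)|w|^2 .
\]
The first coefficient equals $4\Lambda\varphi_{\sigma\sigma}$, and the second equals $\Lambda\tau^2(\mathcal B+O(n^{-2}))$. So this part is at least $c\Lambda E$.

The rest of the commutator is
\[
-2\phi_sQ_1'-\mathrm i(\d_sQ_2'+Q_2'\d_s)+\mathrm i[Q_1,Q_2],
\]
where primes denote $s$-derivatives. By \eqref{e:comm},
\[
\|Q_2'\|+\|[\sA_j,Q_2]\|\le CWn,\qquad\|[\sB_j^2,Q_2]\|\le Cn^3 .
\]
Let $E_1=\sum\|\sA_jw\|^2$. We use the identity $[\sA_j^2,Q_2]=\sA_j[\sA_j,Q_2]+[\sA_j,Q_2]\sA_j$, and move each outer factor $\sA_j$ onto $w$, both here and in $Q_1'$. The three terms then contribute at most
\[
C\tau\big(WE_1^{1/2}\|w\|+n^2\|w\|^2\big)+CWn\|w\|\,\|\d_sw\|+C\big(WnE_1^{1/2}\|w\|+n^3\|w\|^2\big).
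\]
Since $n\le\tau$ and $n\le W$, this is at most $CW(E+E_1)$.

Finally $\phi_s^2+|\phi_\theta|+\|\sB_j\|^2\le C\tau^2$, so
\[
E_1\le(P_+w,w)+CE\le\tau^{-2}\|P_+w\|^2+CE .
\]
As $W=\e^2\Lambda$ and $W\tau^{-2}=\e^2/n$, all the error terms are absorbed for small $\e$. We obtain $\|(P_++P_-)w\|^2\ge c\Lambda E$. This also absorbs $\widetilde V$, and the estimate follows.
\end{proof}

\section{The hypoelliptic wave equation, proof of Theorem \ref{t:main}}\label{s:wave}

By density and homogeneity, we may consider only solutions whose data are finite combinations of eigenfunctions and have norm $1$ in $\H^1_\L\times L^2$. They satisfy $\|u(t)\|_{\H^1_\L}\le C(1+|t|)$ and $\|\L^{1/2}u(t)\|\le1$. Let $\Sc_C$ be the set of pairs $(u,n)$, with $u$ such a solution, for which
\[
n\ge C\qquad\text{and}\qquad\|u\|_{L^2((-T,T)\times\omega)}\le\exp\big(-\Theta^{-1}(\Theta(n)+C)\big).
\]
By \eqref{e:elem}, the last bound is at most $\exp(-e^Cn)$. Also,
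\begin{equation}\label{e:shift}
(u,n)\in\Sc_{C+C'},\quad n'\ge n,\quad\Theta(n')\le\Theta(n)+C'\qquad\Longrightarrow\qquad(u,n')\in\Sc_C .
\end{equation}

\subsection{Step 1: The time of smallness at a point}

In a relatively compact $C^M$ chart $U$, let $\T(U,n,R)$ be the set of $\psi\in C_c^\infty(U)$ such that $\|\d^\alpha\psi\|\le(RN(n))^{|\alpha|}$ for $|\alpha|\le n$. We write $\langle u,\psi\rangle=\int u\psi\,dx$.

\begin{definition}\label{d:rho}
For $x\in\M$, let $\rho(x)$ be the supremum of the $T'\in[0,T]$ for which $x$ has a coordinate neighbourhood $U$ with the following property. For each $R\ge1$ there is $C$ such that
\begin{equation}\label{e:def}
|\langle u_\theta(t),\psi\rangle|\le C\big(e^{-n}+\Gamma_{T'}(t,\theta)\big)
\end{equation}
whenever $(u,n)\in\Sc_C$, $\psi\in\T(U,n,R)$, $|t|\le T'$ and $1/(RN(n))\le\theta\le1$.
\end{definition}

The value $T'=0$ is always admissible, and $\rho$ is lower semicontinuous. Moreover $\rho=T$ on $\omega$. Indeed, for $U\subset\omega$ the left side of \eqref{e:def} is at most $C\theta^{-1/4}\|u\|_{L^2((-T,T)\times\omega)}+C\Gamma_T$.

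The property does not depend on the chart, and is unchanged if $u$ is multiplied by a positive $C^M$ function. To see this, we check that two operations send $\T(U,n,R)$ into $C\,\T(U',n,CR)$, with $C$ independent of $n$. For multiplication by a $C^M$ function or an $n$-cutoff, this is Leibniz's rule. For composition with a $C^M$ diffeomorphism, \eqref{e:coef} shows that the Taylor series of its components, without their constant terms, are majorized up to order $n$ by $Ct/(1-Ct/\delta)$, where $t=x_1+\dots+x_d$. By Fa\`a di Bruno's formula, a derivative of order $p\le n$ of the composite has norm at most a constant times the $p$-th derivative at $0$ of
\[
\exp\Big(dRN(n)\frac{Ct}{1-Ct/\delta}\Big).
\]
Cauchy's inequality on the circle $|t|=p/(2CRN(n))\le\delta/2C$ bounds that derivative by $(C'RN(n))^p$.

In normal coordinates, the equation allows us to use test functions that are rough in $s$.

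\begin{lemma}\label{l:rough}
Let $\K$ be a compact subset of a normal chart on which $\rho>T_1\ge0$. For every large $R$ there is $C$ with the following property. Let $(u,n)\in\Sc_C$, $\theta=1/(RN(n))$ and $|t|\le T_1$. Let $\psi$ be smooth and supported in $\K$, with $\|\d_y^\alpha\psi\|\le(RN(n))^{|\alpha|}$ for $|\alpha|\le n$. Then
\[
|\langle u_\theta(t),\psi\rangle|+|\langle\d_su_\theta(t),\psi\rangle|\le e^{-n/2}.
\]
\end{lemma}

\begin{proof}
Let $H=R_1N(n)$, where $R_1\ge R$ is large. Let $\T_p$ be the set of smooth $\psi$, supported in a fixed compact neighbourhood of $\K$, such that $\|\d_y^\alpha\psi\|\le H^{|\alpha|}$ for $|\alpha|\le p$. We first show that
\begin{equation}\label{e:Ep}
E_p:=\sup\big\{H^{-p-2q}\,|\langle\d_s^p\L^qu_\theta(t),\psi\rangle|:\ \psi\in\T_p,\ p+2q\le n\big\}\le C^{p+1}\qquad(p\le n).
\end{equation}
For $p\le1$ this follows from \eqref{e:normal} and $\|\L^qe^{-\theta\L}\|\le(q/\theta)^q\le H^{2q}$. For higher $p$, write \eqref{e:normal} as $\d_s^2=\sum_{|\alpha|\le2}a_\alpha\d_y^\alpha-\L$. Then
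\[
\d_s^{p+2}\L^qu_\theta=\sum_{i\le p}\sum_{|\alpha|\le2}\binom pi(\d_s^ia_\alpha)\,\d_y^\alpha\d_s^{p-i}\L^qu_\theta-\d_s^p\L^{q+1}u_\theta .
\]
For $\psi\in\T_{p+2}$ and $|\gamma|\le p+2\le n$, Leibniz's rule, \eqref{e:coef} and $n/\delta=N(n)$ give
\[
\binom pi\big\|\d_y^\gamma\big((\d_s^ia_\alpha)\psi\big)\big\|\le CH^{|\gamma|+i}\sum_\beta(C/R_1)^{|\beta|+i}\le C\,2^{-i}H^{|\gamma|+i}.
\]
Integrating by parts in $y$, we get $E_{p+2}\le C\max_{i\le p}E_i$. This proves \eqref{e:Ep}.

Choose $T_2>T_1$ such that $\rho>T_2$ on $\K$. For large $R$ we have $\Gamma_{T_2}(t,\theta)\le e^{-n}$. By a partition of unity made of $n$-cutoffs, we may assume that $\psi\in\T_n$ is supported in a product $I_1\times V_1$, and that \eqref{e:def} holds with $T'=T_2$ on $I_2\times V_1$, where $I_1\Subset I_2$. Let $\chi(s)$ be an $n$-cutoff supported in $I_2$ and equal to $1$ on $I_1$. Let $\Pi$ be the Fourier projection onto $|D_s|\le R_2H$. We split $\psi=\chi\Pi\psi+\chi(1-\Pi)\psi$.

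Both $\chi\Pi\psi$ and its $s$-derivative belong to $CH\,\T(I_2\times V_1,n,R_3)$ for a fixed $R_3$. By \eqref{e:def}, the first piece contributes at most $CHe^{-n}$.

For the second piece, $(1-\Pi)\psi=\d_s^{n-1}\psi_1$, where $\|\d_y^\alpha\psi_1\|\le(R_2H)^{1-n}H^{|\alpha|}$ for $|\alpha|\le n$. Integrate by parts $n-1$ times in $s$ and use \eqref{e:Ep}. This piece contributes at most $CH(CH+Cn)^{n-1}(R_2H)^{1-n}$, which is at most $CHe^{-n}$ for large $R_2$.
\end{proof}

\subsection{Step 2: Propagation of smallness}

\begin{proposition}\label{p:cyl}
In normal coordinates, suppose that $\rho>T_1>L$ on
\[
\big(\{-L\}\times\overline B_r\big)\cup\big([-L,L]\times\d B_r\big).
\]
Then $\rho(0)\ge T_1-L$.
\end{proposition}

\begin{proof}
Fix $A\in(1,\sqrt2)$ and then a small $\e$, as in Proposition \ref{p:carl}, such that $T_1>A(L+2\e)+2\e$. Let $\gamma$ be the reciprocal of a large integer, depending only on $A$ and chosen below.

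\medskip\noindent\emph{The scales.} Let $R\ge1$ and $(u,n)\in\Sc_C$, with $C$ large. Fix an integer $a\ge5\sqrt d\,R$ and put $n_j=\gamma^{-j}an$. By \eqref{e:elem},
\[
\Theta(n_{j+1})-\Theta(n_j)\le\e^{-1}\sqrt{R_0}\,\log(1/\gamma)\,\ell_{n_j}.
\]
Since $\Theta(\infty)=\infty$, it follows that $\sum\ell_{n_j}=\infty$. As $\ell_{n_j}\le\e$, there is $J$ such that
\[
L+\e\le\sum_{j=1}^J\ell_{n_j}\le L+2\e .
\]
The same inequality shows that $\Theta(4n_J)-\Theta(n)$ is bounded independently of $n$. By \eqref{e:shift}, we can therefore ensure that $(u,4n_J)\in\Sc_{C'}$ for any prescribed $C'$, by taking $C$ large. The number $J$ may be unbounded, so we must check that no constant accumulates in the iteration.

\medskip\noindent\emph{Localization.} By lower semicontinuity, there is $0<r'<\frac12\min(L,r)$ such that $\rho>T_1$ on
\[
\K=\big\{(s,y)\in[-L,L]\times\overline B_r:\ s\le-L+r'\ \text{or}\ |y|\ge r-r'\big\}.
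\]
Let $\chi$ be a $4n_J$-cutoff supported in $\{s>-L,\ |y|<r\}$ and equal to $1$ near $[-L+r',L]\times\overline B_{r-r'}$. On $\{s<L\}$, set $v=\chi u$ and $f=[\L,\chi]u$. Then $(\d_\theta+\L)v_\theta=f_\theta$. The derivatives of $\chi$ of order at most two are bounded independently of $n_J$. Hence
\[
\|v(t)\|+\|\d_sv(t)\|+\sum_j\|Z_jv(t)\|+\|f(t)\|\le C_1(1+|t|),
\]
with $C_1$ independent of all the $n_j$. Let $C_0$ be the corresponding constant of Lemma \ref{l:heat}.

Let $\psi\in C_c^\infty(\{s<L\})$ have norm $1$. For $|\alpha|\le4n_J+1$ we have $\|\d_y^\alpha G_{n_J}\psi\|\le(3W_{n_J})^{|\alpha|}$. Moving the tangential derivative in $[\L,\chi]$ onto the test function, we can write
\[
\langle G_{n_J}f_\theta,\psi\rangle=\langle u_\theta,\psi_0\rangle+\langle\d_su_\theta,\psi_1\rangle .
\]
Up to a factor $CW_{n_J}$, the functions $\psi_0,\psi_1$ satisfy the hypotheses of Lemma \ref{l:rough}, with $4n_J$ in place of $n$ and with a fixed large constant, at least $R_0/\e^2$, in place of $R$. That lemma gives $\|G_{n_J}f_{\theta_*}(t)\|\le e^{-n_J}$ for $|t|\le T_1$, for some $\theta_*\le1/\Lambda_{n_J}$. For $j\le J$, the operator $G_{n_j}$ is $G_{n_J}$ followed by a contraction. So Lemma \ref{l:heat} gives
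\begin{equation}\label{e:source}
\|G_{n_j}f_\theta(t)\|\le e^{-n_j}+C_0\Gamma_{T_1}(t,\theta)\qquad\big(|t|\le T_1,\ 1/\Lambda_{n_j}\le\theta\le1\big).
\end{equation}

\medskip\noindent\emph{One step.} Write $\|w\|_S=\|w\|_{L^2(s<S)}+\|\d_sw\|_{L^2(s<S)}$. Let $\mathbf H(j,T',S)$ be the statement
\[
\|G_{n_j}v_\theta(t)\|_S\le e^{-n_j}+C_0\Gamma_{T'}(t,\theta)\qquad\big(|t|\le T',\ 1/\Lambda_{n_j}\le\theta\le1\big).
\]
We claim that, if $1\le j\le J$, $\ell=\ell_{n_j}$, $A\ell\le T'\le T_1$ and $-L\le S\le2\e$, then
\begin{equation}\label{e:step}
\mathbf H(j,T',S)\ \Longrightarrow\ \mathbf H(j-1,T'-A\ell,S+\ell).
\end{equation}
Fix $|t|\le T'-A\ell$, and let $w(\theta,s)=G_{n_j}v_\theta(t,s,\cdot)$. We use the notation of Proposition \ref{p:carl} at the scale $n_j$. Applying \eqref{e:conj} to $v_\theta$ and to $Z_lv_\theta$ gives
\[
\|Pw-G_{n_j}f_\theta\|\le CW_{n_j}e^{-2n_j}
\]
for each $\theta\le1$. Moreover $\Gamma_{T_1}\le\Gamma_{T'}\le e^{-n_jA^2/4\vartheta}$. On $\supp\zeta$, the second property in Lemma \ref{l:weight} gives $e^\phi\Gamma_{T'}\le1$ and $e^\phi\le e^{n_j/2}$. By \eqref{e:source}, $\|e^\phi\zeta Pw\|\le C$.

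The commutator $[P,\zeta]w$ involves only $w$ and $\d_sw$, with coefficients of size $O(\Lambda_{n_j})$. Where $s\le S$, we bound it with $\mathbf H(j,T',S)$ in the same way. On the rest of its support $\phi\le0$, and the a priori bounds suffice. Thus $\|e^\phi P(\zeta w)\|\le Cn_j^C$.

Apply Proposition \ref{p:carl} to $\zeta w$. The last property in Lemma \ref{l:weight} controls $w$ and $\d_sw$ for $S<s<S+\ell$, and $\mathbf H(j,T',S)$ controls them for $s<S$. We find that the mean of $\|w\|_{S+\ell}$ over $\theta\in I/\Lambda_{n_j}$ is at most $e^{-cn_j}$. Here $c>0$ depends only on $A$, provided $n_j$ exceeds a fixed threshold.

We choose $\gamma\le\min(c/2,1/(2\vartheta_1))$. Then $2e^{-cn_j}\le e^{-n_{j-1}}$ and $1/\Lambda_{n_{j-1}}\ge2\vartheta_1/\Lambda_{n_j}$. The second case of Lemma \ref{l:heat} now gives \eqref{e:step}, with the same constant $C_0$.

\medskip\noindent\emph{Conclusion.} The statement $\mathbf H(J,T_1,-L)$ holds because $v=0$ for $s\le-L$. Applying \eqref{e:step} $J$ times, we obtain $\mathbf H(0,T',\e)$ with $T'=T_1-A(L+2\e)$. At $\theta_0=1/\Lambda_{n_0}$, this gives
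\[
\|G_{n_0}v_{\theta_0}(t)\|_{L^2(s<\e)}\le Ce^{-n_0}\qquad(|t|\le T'-2\e).
\]
Let $U=\{|s|<\e,\ |y|<r/2\}$, on which $v=u$, and let $\psi\in\T(U,n,R)$. Let $\Pi$ be the Fourier projection onto $|D_y|\le3\sqrt d\,RN(n)$. Since $W_{n_0}\ge aN(n)$,
\[
\|(1-\Pi)\psi\|\le3^{-n},\qquad\|G_{n_0}^{-1}\Pi\psi\|\le\exp(9dR^2n_0/a^2)\le e^{n_0/2}.
\]
Hence $|\langle u_{\theta_0}(t),\psi\rangle|\le Ce^{-n}$ for $|t|\le T'-2\e$. As $\theta_0\le1/(RN(n))$, Lemma \ref{l:heat} gives \eqref{e:def} with $T'-2\e$ in place of $T'$. Therefore $\rho(0)\ge T_1-A(L+2\e)-2\e$. Let $\e\to0$ and then $A\to1$.
\end{proof}

\subsection{Step 3: From local to global}

\begin{lemma}\label{l:touch}
If $\psi$ is smooth and $\rho-\psi$ has a local minimum at $x_0$, then $|d\psi(x_0)|_\L\le1$.
\end{lemma}

\begin{proof}
Suppose that $p=|d\psi(x_0)|_\L>1$, and take $1<p'<p$. Without changing $d\psi(x_0)$, we may replace $\psi$ by a quadratic polynomial in a chart, such that $\psi(x_0)=\rho(x_0)$ and $\rho\ge\psi+|x-x_0|^2$ near $x_0$. Take normal coordinates for the hypersurface $\{\psi=\psi(x_0)\}$, oriented so that $\d_s\psi(0)=-p$. Near $0$ we have $-2p<\d_s\psi<-p'$.

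Fix a small $r$. On $\{-L\}\times\overline B_r$ we have $\rho\ge\psi>\rho(x_0)+p'L$. On $[-L,L]\times\d B_r$ we have $\rho\ge\rho(x_0)-2pL+cr^2$, which also exceeds $\rho(x_0)+p'L$ when $L$ is small. Proposition \ref{p:cyl} then gives $\rho(x_0)\ge\rho(x_0)+(p'-1)L$, a contradiction.
\end{proof}

\begin{corollary}\label{c:rho}
For all $x\in\M$, we have $\rho(x)\ge T-d_\L(x,\omega)$.
\end{corollary}

\begin{proof}
Embed $\M$ smoothly in a Euclidean space. Let $\gamma:[0,l]\to\M$ go from $x$ to a point of $\omega$, with $\dot\gamma=\sum a_iX_i(\gamma)$ and $\sum a_i^2\le1$. Let $C_X$ be a common Lipschitz constant for the fields $\sum a_iX_i$ with constant coefficients and $\sum a_i^2\le1$. For $\eta>0$, the function
\[
g(\sigma)=\min_{x'\in\M}\big(\rho(x')+\eta^{-1}e^{-2C_X\sigma}|\gamma(\sigma)-x'|^2\big)
\]
is Lipschitz. For almost every $\sigma$, if $x'$ is a minimizer,
\begin{align*}
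g'(\sigma)&=2\eta^{-1}e^{-2C_X\sigma}\big((\gamma-x')\cdot\dot\gamma-C_X|\gamma-x'|^2\big)\\
&\le2\eta^{-1}e^{-2C_X\sigma}(\gamma-x')\cdot\sum a_iX_i(x').
\end{align*}
The last expression is at most $1$, by Lemma \ref{l:touch} applied at $x'$. So $g(l)\le g(0)+l\le\rho(x)+l$. As $\eta\to0$, lower semicontinuity gives $g(l)\to\rho(\gamma(l))=T$.
\end{proof}

\subsection{Step 4: Energy estimates}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Corollary \ref{c:rho}, there is $t_0>0$ such that $\rho>2t_0$ on $\M$. Cover $\M\setminus\omega$ by finitely many open sets $V\Subset U$, where $U$ is a chart on which \eqref{e:def} holds with $T'=2t_0$ and brackets of length at most $k$ span.

Let $(u,n)\in\Sc_C$, $\theta=1/N(n)$ and $|t|\le t_0$. Let $\chi$ be an $n$-cutoff in $U$ equal to $1$ on $V$, and let $\Pi$ be the Fourier projection onto $|D|\le N(n)$. If $\|\psi\|\le1$, then $\chi\Pi\psi\in C\,\T(U,n,R)$ for a fixed $R$. So \eqref{e:def} gives $\|\Pi\chi u_\theta(t)\|\le Ce^{-cn}$. By \eqref{e:sub}, $\|(1-\Pi)\chi u_\theta(t)\|\le CN(n)^{-1/k}$. By the spectral theorem,
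\[
\|u(t)-u_\theta(t)\|\le\theta^{1/2}\|\L^{1/2}u(t)\|\le N(n)^{-1/2}.
\]
Since $k\ge2$, and since $u$ has norm at most $e^{-n}$ on $(-T,T)\times\omega$, we obtain
\[
\|(u_0,u_1)\|_{L^2\times\H^{-1}_\L}\le C\|u\|_{L^2((-t_0,t_0)\times\M)}\le C_2N(n)^{-1/k}.
\]
The first inequality is checked on each eigenspace.

We may assume that $C_2\ge1$. Given a large $\mu$, take $n=\lceil N^{-1}((C_2\mu)^k)\rceil$, so that $C\le n\le2C_2^kN^{-1}(\mu^k)$. If $(u,n)\in\Sc_C$, the left side of \eqref{e:main} is at most $1/\mu$. Otherwise \eqref{e:elem} gives
\[
\|u\|_{L^2((-T,T)\times\omega)}\ge e^{-F_\kappa(\mu^k)},\qquad\kappa=C+\log(2C_2^k),
\]
and \eqref{e:main} holds because its left side is at most $1$.
\end{proof}

\section{On the optimality: proof of Theorems \ref{t:counter} and \ref{t:cost}}\label{s:opt}

In both theorems $\int_1^\infty dr/N(r)<\infty$, so that $\delta(r)\to0$. We work in $(-\frac12,\frac12)\times(\R/2\pi\Z)^2\subset\M_H$ and write $\nabla_H=(X_1,X_2)$. Given $A\ge8$ and a large integer $n_0$, we set
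\[
n_j=2^jn_0,\qquad\delta_j=\delta(n_j),\qquad\ell_j=A\sqrt{\delta_j},\qquad\xi_j=\lceil N(n_j)\rceil,\qquad\lambda=\xi_0 .
\]
Then $\xi_j\le\xi_{j+1}\le2K\xi_j$, $\ell_{j+1}\le\ell_j\le K\ell_{j+1}$ and $\xi_j\ell_j^2\ge A^2n_j$. Let $1\le J\le\infty$, with the convention $n_\infty=\infty$. By \eqref{e:elem},
\begin{equation}\label{e:length}
\Theta(n_J)-\Theta(n_0)\le\sum_{j<J}\ell_j\le CA\big(\Theta(n_J)-\Theta(n_0)\big).
\end{equation}
We use the norm
\[
\tn a=\sum_{|\alpha|\le n_J}\frac{|\alpha|!\,\sup|\d^\alpha a|}{4^{|\alpha|}\,\alpha!\,M_{|\alpha|}} .
\]
It is submultiplicative, because $M_p/p!$ is log-convex.

\subsection{A chain of Fourier modes}

\begin{proposition}\label{p:chain}
There is $A$, depending only on $K$, such that the following holds for large $n_0$. Let $c_0\in\xi_0^{-1}\Z$ and $\Delta=(20K+6)\sum_{j\le J}\ell_j$, and assume that $|c_0|+\Delta\le\frac14$. Then there are a smooth real function $u$ and a smooth symmetric matrix field $B$, both supported in $\{|s-c_0|\le\Delta\}$, such that
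\[
\tn B\le Ce^{-n_0},\qquad\|u\|\ge c\lambda^{-1/4},\qquad\|u\|_{C^2}\le C\lambda^C,\qquad\|(\L_B-\lambda)u\|\le e^{-n_J/2}.
\]
If $J=\infty$, the last bound means that $\L_Bu=\lambda u$.
\end{proposition}

\begin{proof}
We describe $u$ and $B$ for $s\ge c_0$. Near $s=c_0$ we shall have $B=0$ and $u=e^{-\lambda(s-c_0)^2/2}\cos(\lambda(z-c_0y))$. The construction for $s\le c_0$ is the mirror image.

\medskip\noindent\emph{The modes.} Choose $c_{j+1}\in\xi_{j+1}^{-1}\Z$ such that $20K\ell_j\le c_{j+1}-c_j\le(20K+1)\ell_j$. Put
\[
I_j=c_{j+1}+[\ell_j,5\ell_j],\qquad I_j^-=c_{j+1}+[\ell_j,2\ell_j],\qquad I_j^+=c_{j+1}+[4\ell_j,5\ell_j].
\]
The intervals $I_j$ are disjoint and in increasing order. Let $\Phi_j=\xi_j(z-c_jy)$ and $b_j=X_2\Phi_j=\xi_j(s-c_j)$. The function $f(s)\cos\Phi_j$ solves $\L_0u=\lambda u$ when $f''=(b_j^2-\lambda)f$. We take for $f_j$ a positive multiple of the parabolic cylinder function
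\[
D_{\nu_j}\big(\sqrt{2\xi_j}\,(s-c_j)\big),\qquad\nu_j=\frac{\lambda}{2\xi_j}-\frac12\in\Big(-\frac12,0\Big].
\]
The multiples are fixed by $f_0=e^{-\lambda(s-c_0)^2/2}$ and by $f_{j+1}=f_j$ at the midpoint of $I_j$.

Uniformly for bounded $\nu$ and $|\arg x|\le\pi/2$, one has $D_\nu(x)=x^\nu e^{-x^2/4}(1+O(|x|^{-2}))$; see \cite[Section 12.9]{NIST}. Consequently, for large $n_0$, the entire function $f_j$ does not vanish, and satisfies
\begin{equation}\label{e:weber}
|f_j'/f_j+b_j|\le|b_j|/10,
\end{equation}
in the region $|s-c_j|\ge\ell_j/2$, $|\arg(s-c_j)|\le\pi/4$.

On $I_j$ we have $b_j\ge20K\xi_j\ell_j$ and $0<b_{j+1}\le10K\xi_j\ell_j$. So $(\log(f_{j+1}/f_j))'\ge\xi_j\ell_j$ there, and
\begin{equation}\label{e:ratio}
f_{j+1}/f_j\le e^{-A^2n_j}\ \text{ on }I_j^-,\qquad f_j/f_{j+1}\le e^{-A^2n_j}\ \text{ on }I_j^+ .
\end{equation}
By \eqref{e:weber}, $f_j$ decreases on $[c_j+\ell_j,\infty)$, and it loses at least a factor $e^{-n_j}$ across $[c_{j+1}-\ell_j,c_{j+1}]$. Together with \eqref{e:ratio}, this gives by induction
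\begin{equation}\label{e:decay}
f_j\le e^{-n_j}\quad\text{and}\quad f_{j+1}\le e^{-n_j}\qquad\text{for }s\ge\min I_j .
\end{equation}

Define
\[
u=\sum_{j\le J}\chi_j(s)f_j(s)\cos\Phi_j .
\]
The cutoff $\chi_j$ rises from $0$ to $1$ inside $I_{j-1}^-$, equals $1$ up to $I_j^+$, and falls to $0$ inside $I_j^+$. For $j=0$ there is no rise.

\medskip\noindent\emph{Bounds in the algebra.} Fix $j$ and one of the intervals $I_j^\pm$, and drop the index $j$ from $n,\delta,\ell,\xi$. Until $A$ is chosen, the constants depend only on $K$. By \eqref{e:elem},
\begin{equation}\label{e:prod}
\prod_{l\le n}\frac{N(n)}{N(l)}\le K^n\Big(\frac{n^n}{n!}\Big)^{\log_2K}\le e^{Cn}.
\end{equation}
It follows that $\delta^{-p}\le e^{Cn}M_p/p!$ for all $p$. By Cauchy's inequalities, a function that is holomorphic and bounded by $1$ on the polydiscs of radius $\delta$ centred in $I_j^\pm\times\R^2$ has norm $\tn\cdot\le e^{Cn}$ on that set.

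For the cutoff on $I_j^\pm$, convolve a step function with normalized indicator functions of intervals. Use $n+2$ intervals of length $1/N(n)$, and one of length $1/N(l)$ for each $n<l\le n_J$. If $J<\infty$, also convolve with a smooth kernel of very small support. By \eqref{e:length}, the total length of the intervals is at most
\[
3\delta+\int_n^{n_J}\frac{dr}{N(r)}\le3\delta+\sqrt\delta\,\big(\Theta(n_J)-\Theta(n)\big)\le4\sqrt\delta\le\ell/2 .
\]
So the transition fits inside $I_j^\pm$. By \cite[Theorem 1.3.5]{H1}, for $p\le n_J$ and $i\le2$,
\[
|\chi^{(p+i)}|\le2^{p+2}N(n)^2\prod_{l\le p}N(\max(l,n)).
\]
By \eqref{e:prod}, $\chi$, $\chi'$ and $\chi''$ have norm $\tn\cdot\le e^{Cn}$.

\medskip\noindent\emph{The correction.} The function $(\L_0-\lambda)u$ vanishes except over the intervals $I_j^\pm$. Over such an interval, with $j<J$, write
\[
u=f\cos\Phi+\chi\tilde f\cos\tilde\Phi,
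\]
where tildes mark the mode being cut off. Then
\[
(\L_0-\lambda)u=X_2v,\qquad v=-\big(\chi''\tilde f+2\chi'\tilde f'\big)\frac{\sin\tilde\Phi}{\tilde b}.
\]
It suffices to find a symmetric $B$ such that $B\nabla_Hu=(0,v)$. Write $\nabla_Hu/f=g=g_0+g_1$, and define
\begin{gather*}
g_0=\Big(\frac{f'}f\cos\Phi,\ -b\sin\Phi\Big),\qquad g_1=\frac{\nabla_H(\chi\tilde f\cos\tilde\Phi)}f,\\
h=\Big(\frac f{f'}\cos\Phi,\ -\frac{\sin\Phi}b\Big),\qquad w=\Big(0,\frac vf\Big).
\end{gather*}
The point of this choice is the exact identity $h\cdot g_0=1$.

We have $\xi\delta\le2n$ and, for large $n_0$, $\delta\le\ell/10$. On the complex polydiscs, \eqref{e:weber} shows that $b^{\pm1}$, $(f'/f)^{\pm1}$, $\cos\Phi$, $\sin\Phi$ and their counterparts with tildes are bounded by $e^{Cn}$. By \eqref{e:weber} and \eqref{e:ratio}, $\tilde f/f$ is bounded there by $e^{Cn-A^2n}$. Hence
\[
\tn{g_0}+\tn h\le e^{Cn},\qquad\tn{g_1}+\tn w\le e^{Cn-A^2n}.
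\]
We now fix $A$ large. Then $1+h\cdot g_1$ is invertible in the algebra, with inverse of norm at most $2$. Set
\[
p=\frac h{1+h\cdot g_1},\qquad B=w\otimes p+p\otimes w-(w\cdot g)\,p\otimes p .
\]
Since $p\cdot g=1$, we have $Bg=w$, as required. Moreover $\tn B\le e^{-n}$, and $B$ vanishes near the ends of $I_j^\pm$. We add up these corrections over all $j<J$. The sum is smooth and has norm at most $Ce^{-n_0}$.

\medskip\noindent\emph{Conclusion.} For $j\ge1$, \eqref{e:decay} shows that the $j$-th term of $u$ is $O(e^{-n_{j-1}})$. Each derivative costs at most a power of $n_j$. So $u$ is smooth, even if $J=\infty$, and it satisfies the $C^2$ bound. The lower bound on $\|u\|$ comes from the region $|s-c_0|\le\ell_0$. If $J=\infty$, the equation $\L_Bu=\lambda u$ holds everywhere. If $J<\infty$, the only uncorrected error lies over $I_J^+$, and it is $O(n_J^Ce^{-n_J})$ by \eqref{e:decay}.
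\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{t:counter}]
Take $J=\infty$ and $c_0=0$ in Proposition \ref{p:chain}. Since $\Theta(\infty)<\infty$, \eqref{e:length} shows that $\Delta\to0$ as $n_0\to\infty$. The bound $\tn B\le Ce^{-n_0}$ shows that $B$ is of class $C^M$ and as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cost}]
Choose disjoint open intervals $\Omega_i\subset(-\frac14,\frac14)$, $i\ge1$. Since $\int dr/N(r)<\infty$, the convolution used above provides $\zeta_i\in C_c^\infty(\Omega_i)$, equal to $1$ near the closed middle half of $\Omega_i$, with $|\zeta_i^{(p)}|\le C_i2^pM_p$ for all $p$.

Fix $i$ and a large $n_0$, depending on $i$. Take $c_0\in\xi_0^{-1}\Z$ nearest to the centre of $\Omega_i$. Let $J$ be maximal such that $[c_0-\Delta,c_0+\Delta]$ lies in the middle half of $\Omega_i$. It is finite because $\Theta(\infty)=\infty$. Since $\ell_0\to0$ as $n_0\to\infty$, \eqref{e:length} gives
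\begin{equation}\label{e:gain}
\Theta(n_J)-\Theta(n_0)\ge\kappa_i>0,
\end{equation}
with $\kappa_i$ independent of $n_0$.

Let $u$ and $B'$ be given by Proposition \ref{p:chain}. Regard $B'$ as periodic in $s$, and let $B''$ be its partial Fourier sum over frequencies at most $C_3N(n_J)$. We have $|\d^\alpha B'|\le Ce^{-n_0}4^{|\alpha|}M_{|\alpha|}$ for $|\alpha|\le n_J$, and $M_{n_J}\le N(n_J)^{n_J}$. For a large constant $C_3$, Parseval's identity and Sobolev's inequality give
\[
\|B'-B''\|_{C^1}\le e^{-n_J},\qquad|\d^\alpha B''|\le e^{-n_0}C^{|\alpha|+1}M_{|\alpha|}\quad\text{for all }\alpha .
\]
For $|\alpha|>n_J$, the second bound uses that each further derivative costs at most $C_3N(n_J)$.

Put $B_i=\zeta_iB''$. If $n_0$ is large enough, then $|\d^\alpha B_i|\le2^{-i-3}C^{|\alpha|}M_{|\alpha|}$ for all $\alpha$, with $C$ independent of $i$. Thus $B=\sum_iB_i$ is of class $C^M$, and $|B|<1$.

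Return to a fixed $i$, and normalize $u$ in $L^2$. As $B=B''$ near $\supp u$, we have $\|(\L_B-\lambda)u\|\le e^{-n_J/3}$. In particular $\|u\|_{\H^1_{\L_B}}\le\sqrt{\lambda+2}$. Let $U$ solve the wave equation with data $(u,0)$. By Duhamel's formula,
\[
\|U(t)-\cos(t\sqrt\lambda)u\|\le t^2e^{-n_J/3}.
\]
Since $u=0$ on $\omega$, it follows that $\|U\|_{L^2((-T,T)\times\omega)}\le C_Te^{-n_J/3}$.

Take $\mu=2\sqrt{\lambda+2}$, so that $N^{-1}(\mu^2)\le8n_0$. By \eqref{e:elem} and \eqref{e:gain}, if $n_0$ is large enough,
\[
\Theta(n_J/4)-\Theta(8n_0)\ge\kappa_i-\sqrt{\delta_0}\,\log32\ge\kappa(\mu).
\]
Hence $F_{\kappa(\mu)}(\mu^2)\le n_J/4$. The modified estimate would give $\frac12\le CC_Te^{-n_J/12}$. We may take $n_0\ge i$, and then this fails for large $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:eig}]
Letting $\mu\to\infty$ in Theorem \ref{t:main} shows that the first statement implies the second. Taking $u=\cos(t\sqrt\lambda)\varphi$ shows that the second implies the third. By Theorem \ref{t:counter}, the third implies the first.

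For the estimate, apply \eqref{e:main} to the same $u$, with $\mu=\max(\mu_0,2)\sqrt{1+\lambda}$. Then use $F_\kappa(a\xi)\le F_{\kappa+\log a}(\xi)$ for $a\ge1$, which follows from \eqref{e:elem}.
\end{proof}

\small
\begin{thebibliography}{FNRS20}

\bibitem[Bah86]{Ba} H.~Bahouri. Non prolongement unique des solutions d'op\'erateurs ``somme de carr\'es''. \emph{Ann. Inst. Fourier} 36(4):137--155, 1986.

\bibitem[Bon69]{Bo} J.-M.~Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19(1):277--304, 1969.

\bibitem[BZ23]{BZ} N.~Burq and C.~Zuily. Domains of dependence for subelliptic wave equations and unique continuation for fractional powers of H\"ormander's operators. arXiv:2309.05992.

\bibitem[FLL25]{FLL} S.~Filippas, C.~Laurent and M.~L\'eautaud. Unique continuation for Schr\"odinger operators with partially Gevrey coefficients. \emph{Commun. Amer. Math. Soc.} 5:321--391, 2025.

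\bibitem[F\"ur20]{Fu} S.~F\"urd\"os. Geometric microlocal analysis in Denjoy--Carleman classes. \emph{Pacific J. Math.} 307, 2020. arXiv:1805.11320.

\bibitem[FNRS20]{FNRS} S.~F\"urd\"os, D.~N.~Nenning, A.~Rainer and G.~Schindl. Almost analytic extensions of ultradifferentiable functions with applications to microlocal analysis. \emph{J. Math. Anal. Appl.} 481, 2020. arXiv:1904.07634.

\bibitem[Gar93]{Ga} N.~Garofalo. Unique continuation for a class of elliptic operators which degenerate on a manifold of arbitrary codimension. \emph{J. Differential Equations} 104:117--146, 1993.

\bibitem[H\"or83]{H1} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem[H\"or85]{H3} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem[Kan77]{Ka} Y.~Kannai. Off diagonal short time asymptotics for fundamental solutions of diffusion equations. \emph{Comm. Partial Differential Equations} 2:781--830, 1977.

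\bibitem[Kom80]{Kom} H.~Komatsu. Ultradifferentiability of solutions of ordinary differential equations. \emph{Proc. Japan Acad. Ser. A} 56:137--142, 1980.

\bibitem[LL19]{LL15} C.~Laurent and M.~L\'eautaud. Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves. \emph{J. Eur. Math. Soc.} 21:957--1069, 2019.

\bibitem[LL20]{LL21} C.~Laurent and M.~L\'eautaud. Logarithmic decay for damped hypoelliptic wave and Schr\"odinger equations. arXiv:2006.05122.

\bibitem[LL22]{LL} C.~Laurent and M.~L\'eautaud. Tunneling estimates and approximate controllability for hypoelliptic equations. \emph{Mem. Amer. Math. Soc.} 276, 2022. Preprint, 2017.

\bibitem[Mel86]{Mel} R.~Melrose. Propagation for the wave group of a positive subelliptic second-order differential operator. In \emph{Hyperbolic Equations and Related Topics}, Academic Press, 1986.

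\bibitem[Mil74]{Mi} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.} 54:105--117, 1974.

\bibitem[NIST]{NIST} F.~W.~J.~Olver et al., editors. \emph{NIST Handbook of Mathematical Functions}. Cambridge University Press, 2010.

\bibitem[Pli63]{Pl} A.~Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. \emph{Bull. Acad. Polon. Sci.} 11:95--100, 1963.

\bibitem[RS16]{RaS} A.~Rainer and G.~Schindl. Equivalence of stability properties for ultradifferentiable function classes. \emph{RACSAM} 110:17--32, 2016.

\bibitem[Rob91]{Ro} L.~Robbiano. Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques. \emph{Comm. Partial Differential Equations} 16:789--800, 1991.

\bibitem[RS76]{RS} L.~P.~Rothschild and E.~M.~Stein. Hypoelliptic differential operators and nilpotent groups. \emph{Acta Math.} 137:247--320, 1976.

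\bibitem[Tat95]{Ta} D.~Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential Equations} 20:855--884, 1995.

\bibitem[Wat82]{W} K.~Watanabe. Sur l'unicit\'e du prolongement des solutions des \'equations elliptiques d\'eg\'en\'er\'ees. \emph{T\^ohoku Math. J.} 34:239--249, 1982.

\bibitem[Zwo12]{Zw} M.~Zworski. \emph{Semiclassical Analysis}. American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
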